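\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\title{The interchange process at the ballistic scale\\ and the number of relaxed sorting networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the interchange process on $N$ sites after order $N^2$ swaps, the number used by a sorting network. We prove a full large deviation principle at this scale, in which a surface tension takes the place of the Dirichlet energy. For the reverse permutation we solve the problem exactly: at every time $t\geq1$ the logarithm of its probability is given, up to $O(N\log N)$, by a closed expression in complete elliptic integrals. This yields the exponential asymptotics of the number of ways to write the reverse permutation as a product of $mN^2$ adjacent transpositions, for every $m>1/2$. The formula interpolates between Stanley's count of sorting networks and the energy of the sine curve process.
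\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns rare events for the \emph{interchange process} on the interval. Particles labelled $1,\ldots,N$ occupy the sites $1,\ldots,N$. Every edge has a Poisson clock of rate $1$, and when it rings the two particles on that edge change places. We write $\eta_t(i)$ for the position at time $t$ of the particle started at $i$, and $p_t(\sigma)=\Pp(\eta_t=\sigma)$ for $\sigma$ in the symmetric group $\Ss_N$.

At times $t\ll N^2$ a typical particle has moved by $o(N)$, so every macroscopic rearrangement is a large deviation. Such rearrangements are described by \emph{permutons}, which are probability measures on $[0,1]^2$ with uniform marginals. Their evolution is described by \emph{permuton processes}, which are random continuous paths in $[0,1]$ that are uniformly distributed at each time (\cite{RVV19}).

Kotowski and Vir\'ag (\cite{KV22}) showed that at times $t=N^\alpha$, $1<\alpha<2$, large deviations are governed by the Dirichlet energy of the trajectories. This is the action in Brenier's formulation of the incompressible Euler equations (\cite{Bre89}), and their lower bound applies to sufficiently regular solutions of these equations. Their motivation came from sorting networks, which consist of $\binom N2$ swaps. That number of swaps corresponds to the excluded value $\alpha=1$, which we call the \emph{ballistic scale}. At this scale a particle that travels a distance of order $N$ has to bias a positive fraction of its jumps. The system is then far from local equilibrium, and the particles cannot be treated as independent.

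We establish the large deviation principle at the ballistic scale, and we compute the cost of the least likely permutation, the reverse one, in closed form.

\paragraph{Main results.}

Fix $T>0$. Let $\mu^N$ be the empirical distribution of the $N$ trajectories $(\eta_{tN}(i)/N,\ 0\le t\le T)$. It is a random element of the space $\mathcal M(\mathcal D)$ of probability measures on c\`adl\`ag paths. Put
\[
\psi(v)=|v|\log(2+|v|),
\]
and let $\mathcal V$ be the set of mean zero distributions $\nu$ on $\R$ with $\int\psi\,d\nu<\infty$.

Suppose that $\pi$ is the law of a permuton process $X$ with absolutely continuous paths and $\E\int_0^T\psi(\dot X_t)\,dt<\infty$. Let $\nu_{t,x}$ be the conditional law of $\dot X_t$ given $X_t=x$. Differentiating the constant function $t\mapsto\E f(X_t)$ shows that $\nu_{t,x}\in\mathcal V$ for almost all $(t,x)$. In Section \ref{sec:tension} we define a \emph{surface tension} $S:\mathcal V\to[0,\infty)$ by a subadditive limit. The rate function is
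\[
I(\pi)=\int_0^T\!\!\int_0^1S(\nu_{t,x})\,dx\,dt,
\]
with $I(\pi)=\infty$ for all other $\pi\in\mathcal M(\mathcal D)$. By $\pi_{s,t}$ we denote the law of $(X_s,X_t)$.

\begin{theoremalph}[Large deviations at the ballistic scale]\label{th:A}
The function $I$ has compact level sets. For every open $\mathcal O$ and closed $\mathcal C$ in $\mathcal M(\mathcal D)$,
\begin{align*}
\liminf_{N\to\infty}N^{-2}\log\Pp(\mu^N\in\mathcal O)&\geq-\inf_{\mathcal O}I,\\
\limsup_{N\to\infty}N^{-2}\log\Pp(\mu^N\in\mathcal C)&\le-\inf_{\mathcal C}I.
\end{align*}
Moreover, if $\sigma_N\in\Ss_N$ converge to a permuton $\mu$, then
\[
\lim_{N\to\infty}N^{-2}\log p_{TN}(\sigma_N)=-\min\{I(\pi):\pi_{0,T}=\mu\}.
\]
\end{theoremalph}

We have no closed formula for $S$. Nevertheless, the minimum can be found for the reverse permutation $\rev_N(i)=N+1-i$. Let $K,E$ be the complete elliptic integrals of modulus $k\in(0,1)$, and let $K',E'$ be those of modulus $k'=\sqrt{1-k^2}$. Define $\Phi:[0,\infty)\to[0,\infty)$ by
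\begin{equation}\label{eq:Phi}
\Phi(0)=\Phi'(0)=0,\qquad \Phi''(u)=2\pi\frac{K'}{K}\quad\text{at}\quad u=\Big(\frac{kK}{K-E}\Big)^2-1 .
\end{equation}
Both integrations are carried out in Lemma \ref{lm:Phi}.

\begin{theoremalph}[The probability of reversal]\label{th:B}
There is an absolute constant $C$ such that for all $N\geq2$ and all $t\geq1$
\[
\Big|\log p_t(\rev_N)+2t^2\,\Phi\Big(\frac N{2t}\Big)\Big|\le CN\log N .
\]
\end{theoremalph}

In particular, for the reverse permuton the minimum in Theorem \ref{th:A} equals $2T^2\Phi(\frac1{2T})$. The main term in Theorem \ref{th:B} dominates the error for all $t\ll N^2/\log N$, so the theorem also covers the time scales of \cite{KV22}. There it reads
\[
-\log p_t(\rev_N)=\frac{\pi^2N^3}{48\,t}-\frac{\pi^2N^4}{256\,t^2}+O\Big(\frac{N^5}{t^3}+N\log N\Big),
\]
and the Dirichlet energy accounts only for the first term.

\paragraph{Relaxed sorting networks.}

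By a \emph{relaxed sorting network} of length $M$ we mean a sequence of $M$ adjacent transpositions whose product is exactly $\rev_N$. Let $W(N,M)$ be their number. It is positive precisely when $M-\binom N2$ is even and nonnegative.

For $M=\binom N2$ these are the sorting networks of \cite{AHRV07}. Stanley's formula (\cite{Sta84}) gives
\[
W(N,M)=(N-1)^M\exp\big\{-(\log2-\tfrac14+o(1))N^2\big\},
\]
and Dauvergne (\cite{Dau22}) proved that the trajectories in a random sorting network converge to the sine curve process. For $M\sim\frac12N^{2+\kappa}$, $0<\kappa<1$, networks whose product is only close to $\rev_N$ were counted in \cite{KV22}, and the constant in the exponent is the energy of the same process. We know of no earlier asymptotics for the lengths $M\sim mN^2$ which lie between these two cases.

\begin{theorem}\label{th:count}
Let $M/N^2\to m\in(\frac12,\infty)$, with $M-\binom N2$ even. Then
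\[
W(N,M)=(N-1)^M\exp\big\{-(\mathcal J(m)+o(1))N^2\big\},
\]
where
\[
\mathcal J(m)=\max_{T>0}\Big\{2T^2\Phi\Big(\frac1{2T}\Big)-T+m-m\log\frac mT\Big\}.
\]
The maximum is attained at a unique point $T_m$. As $m\downarrow\frac12$ we have $\mathcal J(m)\to\log2-\frac14$, and as $m\to\infty$ we have $\mathcal J(m)\sim\pi^2/(48m)$.
\end{theorem}

The first limit is Stanley's constant. In the second, $m=\frac12N^\kappa$ gives the exponent $\frac{\pi^2}{24}N^{2-\kappa}$, and $\frac{\pi^2}{24}$ is the energy of the sine curve process on $[0,1]$. (The value $\frac{\pi^2}6$ printed in \cite{KV22} is its energy on $[-1,1]$.) Thus the two known constants are the two ends of one analytic function.

The trajectories satisfy a variational principle.

\begin{theorem}\label{th:shape}
In the setting of Theorem \ref{th:count} take a uniformly random relaxed sorting network of length $M$. Perform its swaps at the order statistics of $M$ independent uniform points of $[0,T_m]$. Let $\mathcal K_m$ be the set of minimizers of $I$ among permuton processes on $[0,T_m]$ with $X_{T_m}=1-X_0$. For every $\eps>0$ there is $c>0$ such that, for large $N$, the empirical distribution of the rescaled trajectories is within $\eps$ of $\mathcal K_m$ with probability at least $1-e^{-cN^2}$.
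\end{theorem}

We do not identify $\mathcal K_m$. It remains open whether it is a single point and whether it contains the sine curve process.

\section{Preliminaries}

\subsection{Permutons and stochastic processes}

We identify $\sigma\in\Ss_N$ with the uniform measure on the points $(i/N,\sigma(i)/N)$, and convergence of permutations means weak convergence of these measures. Every law on $[0,1]^{r+1}$ with uniform marginals is a limit of the empirical measures of tuples $(\mathrm{id},\sigma_1,\ldots,\sigma_r)$: take the ranks in an i.i.d.\ sample of size $N$.

The space $\mathcal D$ of c\`adl\`ag paths $[0,T]\to[0,1]$ carries the Skorokhod metric, which is bounded by the uniform metric. The corresponding Wasserstein distance $d_{\mathcal W}$ metrizes weak convergence in $\mathcal M(\mathcal D)$. The letter $C$ denotes absolute constants, which may change from line to line, and $\asymp$ means equality up to such constants.

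The function $\psi$ is convex and satisfies $\psi(\lambda v)\le\lambda^2\psi(v)$ for $\lambda\geq1$. Hence $\psi(v+w)\le2\psi(v)+2\psi(w)$.

\subsection{Monotonicity and shift invariance}\label{sec:monotone}

For a permutation $\sigma$ let $h_\sigma(a,b)=\#\{i\le a:\sigma(i)>b\}$. The \emph{Bruhat order} is given by $\sigma\le\sigma'$ if $h_\sigma\le h_{\sigma'}$. Its largest element is $\rev_N$, and putting some of the values of $\sigma$ in increasing order can only decrease $\sigma$ (see \cite{BB05}). We need the censoring inequality of Peres and Winkler (\cite{PW13}), adapted to permutations by Lacoin (\cite[Section 3 and Appendix A]{Lac16}).

\begin{proposition}\label{prop:censor}
The function $p_t$ is nonincreasing in the Bruhat order. If rings are suppressed according to a deterministic, piecewise constant schedule, then the law of $\eta_t$ becomes stochastically smaller.
\end{proposition}

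We will use three consequences.
\begin{enumerate}
\item[(M1)] The probability $p_t(\rev_N)$ is nondecreasing in $t$.
\item[(M2)] On a longer interval, $N$ given particles are in reverse order at time $t$ with probability at most $p_t(\rev_N)$. Indeed, given the evolution of the set of sites they occupy, their relative order is a censored interchange process. In particular $p_t(\rev_N)$ is nonincreasing in $N$.
\item[(M3)] Divide the labels into consecutive intervals, called colors. For a configuration of colors $\chi$, let $\sigma_\chi$ be the permutation producing $\chi$ which is increasing on each color. If $\chi'$ is produced by some permutation above $\sigma_\chi$, then $\chi'$ is at most as likely as $\chi$ at time $t$. Indeed, $\sigma_{\chi'}g\geq\sigma_\chi g$ for every $g$ which preserves the colors (\cite[Sections 2.2--2.5]{BB05}).
\end{enumerate}
By exhaustion, these comparisons apply also to the interchange process on $\Z$.

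Let $h_t(a,b)$ be the height function of the process on $\Z$ at time $t$. The next statement is the shift invariance of Borodin, Gorin and Wheeler (\cite{BGW22}) and Galashin (\cite{Gal21}). It is used in this form for the multi-species asymmetric exclusion process in \cite{Zha24}, and the symmetric case follows by letting the asymmetry tend to zero.

\begin{proposition}\label{prop:shift}
The vectors $(h_t(a,N-a))_{1\le a<N}$ and $(h_t(0,N-2a))_{1\le a<N}$ have the same distribution.
\end{proposition}

\subsection{Elliptic integrals}

\begin{lemma}\label{lm:Phi}
The map $k\mapsto u$ in \eqref{eq:Phi} is a decreasing analytic diffeomorphism from $(0,1)$ onto $(0,\infty)$, and
\begin{align}
\Phi'(u)&=2\pi u\frac{K'}K-\frac{\pi^2}{K(K-E)},\label{eq:Phi1}\\
\Phi(u)&=\frac u2\,\Phi'(u)-\frac{\pi^2}6\,\frac{(1+k^2)E-k'^2K}{(K-E)^3}.\label{eq:Phi0}
\end{align}
We have $\Phi''(u)\asymp\log(1+u)$ and
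\begin{align*}
\Phi'(u)&=\tfrac{\pi^2}4u^2-\tfrac{\pi^2}8u^3+O(u^4)&&\text{as }u\to0,\\
\Phi'(u)&=2u\log(4u)-2u+1+O(1/u)&&\text{as }u\to\infty.
\end{align*}
\end{lemma}

\begin{proof}
Recall that $\frac{d}{dk}(kK)=E/k'^2$ and $\frac d{dk}(K-E)=kE/k'^2$, and recall Legendre's relation $KE'+K'E-KK'=\pi/2$. They give
\begin{gather*}
\frac d{dk}\frac{kK}{K-E}=-\frac{E(E-k'^2K)}{k'^2(K-E)^2}<0,\qquad
\frac d{dk}\frac{K'}K=-\frac\pi{2kk'^2K^2},\\
\frac d{dk}\big[K(K-E)\big]=\frac{u(K-E)^2}{kk'^2},\qquad
\frac d{dk}\big[(1+k^2)E-k'^2K\big]=3kE.
\end{gather*}
It follows that the two sides of \eqref{eq:Phi1} have the same derivative, and then the same holds for \eqref{eq:Phi0}.

As $k\to1$ we have $K\to\infty$, while $k=1$, $E=1$ and $K'=\pi/2$ up to $O(e^{-K})$. So $u\sim2/K$, and the right-hand sides of \eqref{eq:Phi1} and \eqref{eq:Phi0} tend to $0$, which proves both formulas. We also get $\Phi''(u)=\pi^2(1-(1+u)^{-1/2})$ up to an error exponentially small in $1/u$.

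As $k\to0$ the power series give $u=4k^{-2}-2+O(k^2)$, $e^{\pi K'/K}=4u+O(1/u)$ and $\pi^2/(K(K-E))=2u-1+O(1/u)$. The remaining claims follow.
\end{proof}

We write $\EE(N,t)=2t^2\Phi(N/(2t))$. By the lemma,
\begin{equation}\label{eq:size}
\EE(N,t)\asymp N^2\log(1+N/t).
\end{equation}

\subsection{Proof outline and structure of the paper}

The proof of Theorem \ref{th:A} follows the general plan of variational principles for tilings (\cite{CKP01}): cut space-time into nearly homogeneous pieces and add up their costs. The difficulty is that all particles are distinguishable and their speeds are unbounded. In Section \ref{sec:cost} we use the hook length formula to show that every permutation with small displacements is cheap, which allows us to correct the errors made in gluing. The surface tension is constructed in Section \ref{sec:tension}, and the large deviation bounds are proved in Section \ref{sec:ldp}.

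The proof of Theorem \ref{th:B} is independent of these sections. Shift invariance and censoring turn reversal into the event that the exclusion process goes from a step to an alternating configuration. Shift invariance was used in this way for the asymmetric process at its typical absorption or mixing time in \cite{BGR22} and \cite{Zha24}. In Section \ref{sec:laguerre} we estimate the probability of this event by means of the Laguerre ensembles of random matrix theory. This reduces the problem to the eigenvalues of one integral operator, which we find in Section \ref{sec:eigen} by potential theory. Theorem \ref{th:B} and the results on relaxed sorting networks are deduced in Section \ref{sec:asymptotics}.

\section{The cost of a permutation}\label{sec:cost}

Call $F_t(\sigma)=-\log p_t(\sigma)$ the \emph{cost} of $\sigma$. By the Markov property, $F_{s+t}(\sigma\sigma')\le F_s(\sigma)+F_t(\sigma')$. Put
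\[
\|\sigma\|_t=\frac1N\sum_{i=1}^N\psi\Big(\frac{\sigma(i)-i}t\Big),\qquad
d_t(\sigma,\sigma')=\min\{\|\rho\|_t+\|\rho'\|_t:\ \sigma'\rho=\rho'\sigma\}.
\]

Let $J_i(t)$ be the number of jumps of particle $i$ up to time $t$. For bounded deterministic functions $g_i\geq0$ we have
\begin{equation}\label{eq:exp}
\E\exp\Big\{\sum_i\int_0^tg_i\,dJ_i\Big\}\le\exp\Big\{\sum_i\int_0^t(e^{2g_i(s)}-1)\,ds\Big\}.
\end{equation}
Indeed, the compensator in the exponential martingale is the sum of $e^{g_i+g_j}-1$ over neighboring particles $i,j$, and $e^{g_i+g_j}\le\frac12(e^{2g_i}+e^{2g_j})$.

\begin{lemma}\label{lm:route}
For all $\sigma\in\Ss_N$ and $t>0$,
\[
\tfrac14\|\sigma\|_t-C\le\frac{F_t(\sigma)}{Nt}\le1+C\|\sigma\|_t .
\]
\end{lemma}

\begin{proof}
Let $d_i=\sigma(i)-i$. The lower bound follows from \eqref{eq:exp} with $e^{2g_i}=2+|d_i|/t$, because $J_i(t)\geq|d_i|$ when $\eta_t=\sigma$.

For the upper bound we sort by halving. Take $L$ with $2^L\geq N$ and $r\in\{0,\ldots,2^L-1\}$. The blocks of level $k$ are the level sets of $x\mapsto\lfloor(x+r)/2^k\rfloor$ in $\{1,\ldots,N\}$. Let $\sigma_k$ send each particle $i$ to the block of level $k$ containing $\sigma(i)$, preserving the order of the particles sent to the same block. Then $\sigma_{L+1}=\mathrm{id}$ and $\sigma_0=\sigma$. For an inversion $(i,j)$ of $\sigma$, let $k(i,j)$ be the lowest level at which $\sigma(i)$ and $\sigma(j)$ share a block. The length $\ell_k$ of $\sigma_{k-1}\sigma_k^{-1}$ is the number of inversions with $k(i,j)=k$.

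On each block of level $k$, the permutation $\sigma_{k-1}\sigma_k^{-1}$ separates two interleaved sequences. The reduced words of such a permutation are in bijection with the standard Young tableaux of a shape whose hooks are shorter than $2^k$. The hook length formula therefore gives
\[
p_s(\sigma_{k-1}\sigma_k^{-1})\geq e^{-Ns}(s/2^k)^{\ell_k}.
\]
Let $k_0=\log_2t$, and write $t=s_1+\dots+s_{L+1}$ with $s_k\geq\frac t4\,2^{-|k-k_0|}$. By subadditivity,
\[
F_t(\sigma)\le Nt+\log4\sum_{\text{inversions }(i,j)}\big(1+(k(i,j)-k_0)_+\big).
\]
Now choose $r$ uniformly at random. If $\Delta=|\sigma(i)-\sigma(j)|$, then $k(i,j)>k$ with probability at most $\Delta/2^k$. So the summand has mean at most $C\log(2+\Delta/t)$. An inversion satisfies $|i-j|+\Delta=|d_i-d_j|$. Charge it to the one of its two particles with the larger displacement. Then particle $i$ is charged at most $4|d_i|$ times, always with $\Delta\le2|d_i|$, and the bound follows.
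\end{proof}

\begin{lemma}\label{lm:cont}
For $t\le s\le3t$ and $0<\eps\le1$ we have
\begin{align}
|F_s(\sigma)-F_t(\sigma)|&\le CN(s-t)(1+\|\sigma\|_t),\label{eq:time}\\
|F_t(\sigma)-F_t(\sigma')|&\le CNt\big(\eps(1+\|\sigma\|_t)+\eps^{-1}d_t(\sigma,\sigma')\big).\label{eq:space}
\end{align}
\end{lemma}

\begin{proof}
The function $e^{(N-1)s}p_s(\sigma)$ is a power series in $s$ with nonnegative coefficients. Hence $(N-1)s-F_s(\sigma)$ is increasing and convex in $\log s$. By Lemma \ref{lm:route} its absolute value on $[t,9t]$ is at most $CNt(1+\|\sigma\|_t)$. This bounds its derivative on $[t,3t]$ and proves \eqref{eq:time}.

Write $\sigma'=\rho'\sigma\rho^{-1}$ with $\|\rho\|_t+\|\rho'\|_t=d_t(\sigma,\sigma')$. Performing each of $\rho^{-1}$ and $\rho'$ in time $\eps t$, we get
\[
F_{(1+2\eps)t}(\sigma')\le F_t(\sigma)+N\eps t\big(2+C\eps^{-2}d_t(\sigma,\sigma')\big).
\]
The same holds with $\sigma$ and $\sigma'$ exchanged. Since $\|\sigma'\|_t\le C(\|\sigma\|_t+d_t(\sigma,\sigma'))$, \eqref{eq:space} follows from \eqref{eq:time}.
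\end{proof}

\paragraph{Subsequential limits.}
For a permuton $\mu$, the law of $(X,Y)$, let $\|\mu\|_t=\E\psi(\frac{Y-X}t)$. Let $d_t(\mu,\mu')$ be the infimum of $\E[\psi(\frac{X-X'}t)+\psi(\frac{Y-Y'}t)]$ over couplings of $\mu$ and $\mu'$. If $\sigma_N\to\mu$ and $\sigma_N'\to\mu'$, then $\|\sigma_N\|_{tN}\to\|\mu\|_t$ and $d_{tN}(\sigma_N,\sigma_N')\to d_t(\mu,\mu')$, because an optimal coupling of two uniform measures on $N$ points can be taken to be a matching.

By Lemma \ref{lm:cont} and the Arzel\`a--Ascoli theorem, every sequence of values of $N$ has a subsequence along which
\begin{equation}\label{eq:sublimit}
N^{-2}F_{t_NN}(\sigma_N)\to\FF_t(\mu)\qquad\text{whenever }t_N\to t>0,\ \sigma_N\to\mu,
\end{equation}
for some continuous function $\FF\geq0$. We fix such a subsequence until the end of Section \ref{sec:ldp}. The bounds above become
\begin{gather}
\tfrac14\|\mu\|_t-C\le t^{-1}\FF_t(\mu)\le1+C\|\mu\|_t,\label{eq:F1}\\
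t^{-1}|\FF_t(\mu)-\FF_t(\mu')|\le C\big(\eps(1+\|\mu\|_t)+\eps^{-1}d_t(\mu,\mu')\big).\label{eq:F2}
\end{gather}
Subadditivity also passes to the limit. If $X,Y,Z$ are uniform on $[0,1]$, then $\FF_{s+t}(X,Z)\le\FF_s(X,Y)+\FF_t(Y,Z)$, where a pair stands for its law.

\section{Surface tension}\label{sec:tension}

\paragraph{Cutting the interval.}
Fix $V\geq1$ and an integer $q\geq1$, and let $t\geq1$. By $C'$ we denote constants which may depend on such fixed data, but not on $N$, $t$ or the block length $w$ below. Call a permutation \emph{tame} if it moves each particle by at most $Vt$. Suppose two tame permutations of $n$ sites differ at $a$ particles. By \eqref{eq:space}, for every $\eps\in(0,1]$ their costs differ by at most
\begin{equation}\label{eq:tame}
C't(\eps n+a/\eps).
\end{equation}

Let $\sigma\in\Ss_N$ be tame, and let $B$ be an interval which has length at least $2Vt$ or contains $1$ or $N$. At each end of $B$, as many particles leave as enter. Define a permutation $\sigma^B$ of $B$ as follows. It agrees with $\sigma$ on the particles that stay in $B$. It sends the particles that would leave through a given end, in increasing order, to the places of those that would enter through that end. Clearly $\sigma^B$ is tame.

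\begin{lemma}\label{lm:cut}
Let $\sigma\in\Ss_N$ be tame and let $w\in[2Vt,N]$ be a multiple of $q$. There is a multiple $r$ of $q$ such that the blocks $B$ obtained by cutting the edges $(x,x+1)$ with $x\equiv r\pmod w$ satisfy
\[
\Big|F_t(\sigma)-\sum_BF_t(\sigma^B)\Big|\le C'Nt\Big(\sqrt{\frac tw}+\frac{\log w}t\Big).
\]
\end{lemma}

\begin{proof}
For any $r$, let $\tilde\sigma\in\Ss_N$ act as $\sigma^B$ on each block. It differs from $\sigma$ at no more than $C'Nt/w$ particles. Forbidding the cut edges to ring costs at most $2Nt/w$. So \eqref{eq:tame} with $\eps=\sqrt{t/w}$ gives the required upper bound on $F_t(\sigma)$.

For the lower bound, note that $F_t(\sigma)\le C'Nt$. By the Poisson tail bound, for a large enough $C'$ the event that $\eta_t=\sigma$ with at most $C'Nt$ swaps has probability at least $p_t(\sigma)/2$. On this event some $r$ has at most $C'qNt/w$ rings on its cut edges. Erasing these rings changes only the trajectories of the particles that used them. The resulting process ends in a permutation $\sigma'$ which preserves the blocks and differs from $\sigma$ at no more than $2C'qNt/w$ particles. There are at most $w^{N+1}$ pairs $(r,\sigma')$, so one such pair satisfies
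\[
\prod_Bp_t(\sigma'|_B)\geq\frac{p_t(\sigma)}{2w^{N+1}}.
\]

The permutation $\sigma'$ need not be tame. Let $A$ be the set where it differs from $\tilde\sigma$, so that $|A|\le C'Nt/w$. Let $\sigma''$ be obtained by putting the values of $\sigma'$ on $A$ in increasing order. By Proposition \ref{prop:censor}, $p_t(\sigma''|_B)\geq p_t(\sigma'|_B)$ for each block. Since $\sigma'(A)=\tilde\sigma(A)$ and the increasing matching minimizes the largest displacement, $\sigma''$ is tame. Applying \eqref{eq:tame} to $\sigma''|_B$ and $\sigma^B$ and summing over the blocks finishes the proof.
\end{proof}

\paragraph{Homogeneous permutations.}
Call $\nu\in\mathcal V$ \emph{simple} if $\nu=\frac1q\sum_{r=0}^{q-1}\delta_{v_r}$ with rational $v_r$. Choose $V\geq\max(1,|v_r|)$ and an integer $t_0\geq1$ with $t_0v_r\in q\Z$ for all $r$. For $t\in t_0\mathbb N$ put
\[
\theta_t(i)=i+t\,v_{i\bmod q}.
\]
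This is a tame bijection of $\Z$, and $\theta_{s+t}=\theta_s\theta_t$. As $\nu$ has mean zero, equally many particles cross each edge in the two directions. So $\theta_t^B$ is defined as above for every interval $B$ of length at least $2Vt$. Let
\[
f(w,t)=\frac{F_t(\theta_t^{[1,w]})}{wt},\qquad f(t)=\limsup_{w\to\infty}f(w,t).
\]
The permutations $\theta^{[1,w]}_s\theta^{[1,w]}_t$ and $\theta^{[1,w]}_{s+t}$ differ at a number of particles that stays bounded as $w\to\infty$. By \eqref{eq:tame}, $tf(t)$ is subadditive on $t_0\mathbb N$. We define
\[
S(\nu)=\lim_{t\to\infty,\ t\in t_0\mathbb N}f(t).
\]
This does not involve the subsequence fixed in \eqref{eq:sublimit}. Estimate \eqref{eq:Scont} below shows that it does not depend on the way $\nu$ is written as a sum.

\begin{proposition}\label{prop:local}
Fix simple laws $\nu_1,\ldots,\nu_n$. Let $X$ be uniform on $[0,1]$, and let $W$ have conditional law $\nu_l$ given $X=x\in(\frac{l-1}n,\frac ln]$. For all small $\tau>0$ there is a uniform random variable $Y$ with $|Y-X|\le C'\tau$ and $\Pp(Y\neq X+\tau W)\le C'\tau$ such that
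\[
\Big|\tau^{-1}\FF_\tau(X,Y)-\frac1n\sum_{l=1}^nS(\nu_l)\Big|\le C'\tau^{1/4}.
\]
\end{proposition}

\begin{proof}
Take $q$, $V$ and $t_0$ common to all $\nu_l$, and let $f_l$ be the function $f$ of $\nu_l$. Let $\sigma\in\Ss_N$ act on $J_l=(\frac{l-1}nN,\frac lnN]$ as the permutation $\theta_t^{J_l}$ built from $\nu_l$. Apply Lemma \ref{lm:cut}. For all but a bounded number of blocks, $\sigma^B$ is a translate of $\theta_t^{[1,w]}$ for the appropriate $l$. Each of the other blocks costs at most $C'wt$. Hence
\begin{equation}\label{eq:blocks}
\Big|\frac{F_t(\sigma)}{Nt}-\frac1n\sum_lf_l(w,t)\Big|\le C'\Big(\sqrt{\frac tw}+\frac{\log w}t+\frac wN\Big).
\end{equation}
Using this for a single law and letting $N\to\infty$, we get
\[
|f_l(t)-f_l(w,t)|\le C'\Big(\sqrt{\frac tw}+\frac{\log w}t\Big).
\]
So $f_l(w,t)$ may be replaced by $f_l(t)$ in \eqref{eq:blocks}. Now let $N\to\infty$ with $t\sim\tau N$ and $w\sim\sqrt\tau N$. For $(X,W,Y)$ take a subsequential limit of $(i/N,v_{i\bmod q},\sigma(i)/N)$, where $i$ is uniform and the velocity is read from the interval $J_l$ containing $i$.
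\end{proof}

Let $(W,W')$ be a coupling of two simple laws $\nu,\nu'$. Apply the proposition with $n=1$ to each of them, use \eqref{eq:F2} and let $\tau\to0$. This gives
\begin{equation}\label{eq:Scont}
|S(\nu)-S(\nu')|\le C\big(\eps(1+\E\psi(W))+\eps^{-1}\E\psi(W-W')\big).
\end{equation}
Every $W$ with law in $\mathcal V$ can be coupled to variables $W_n$ with simple laws so that $\E\psi(W-W_n)\to0$. To see this, average the quantile function over a fine grid and perturb its values to rationals with sum zero. Thus $S$ extends uniquely to $\mathcal V$ so that \eqref{eq:Scont} remains true.

\paragraph{The rate function.}
For a partition $\Pi=\{0=t_0<\dots<t_r=T\}$ and a process $\pi$ with uniform marginals at these times, let
\[
I^\Pi(\pi)=\sum_{i=1}^r\FF_{t_i-t_{i-1}}(\pi_{t_{i-1},t_i}).
\]
This increases under refinement. Let $\Pi_k$ be the partition into $2^k$ equal intervals.

\begin{proposition}\label{prop:rate}
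For every permuton process $\pi$ we have $I(\pi)=\sup_kI^{\Pi_k}(\pi)$.
\end{proposition}

\begin{proof}
By continuity of $\FF$, the supremum over $k$ equals the supremum over all partitions. If it is finite, then by \eqref{eq:F1} and monotone convergence the paths are absolutely continuous and $\E\int_0^T\psi(\dot X_t)\,dt<\infty$. So we may assume that the last two properties hold.

Let $v(t,x,\cdot)$ be the quantile function of $\nu_{t,x}$. On an extended probability space we can write $\dot X_t=v(t,X_t,\phi_t)$, where $\phi_t$ is uniform on $[0,1]$ and independent of $X_t$. (This is the color variable of \cite{KV22}.) Given $\eps\in(0,1]$, choose a function $\tilde v$ which is constant and rational on the cells of a regular grid and satisfies
\[
\int_0^1\tilde v(t,x,\phi)\,d\phi=0,\qquad\iiint\psi(v-\tilde v)\,d\phi\,dx\,dt\le\eps^2.
\]
Let $\tilde\nu_{t,x}$ be the law of $\tilde v(t,x,\phi)$ for uniform $\phi$. These are finitely many simple laws. For each $t$ apply Proposition \ref{prop:local} to $X=X_t$ and $W=\tilde v(t,X_t,\phi_t)$, and call the resulting permuton $\Theta_t$. Then
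\[
\int_0^{T-\tau}d_\tau(\pi_{t,t+\tau},\Theta_t)\,dt\le C\,\E\int_0^{T-\tau}\psi\Big(\frac{X_{t+\tau}-X_t}\tau-\dot X_t\Big)dt+C\eps^2+C'\tau .
\]
The first term on the right tends to $0$ with $\tau$, by Jensen's inequality and continuity of translations in $L\log L$. Put
\[
A(\tau)=\frac1\tau\int_0^{T-\tau}\FF_\tau(\pi_{t,t+\tau})\,dt.
\]
By \eqref{eq:F2} and Proposition \ref{prop:local}, every limit point of $A(\tau)$ as $\tau\to0$ is within $O(\eps)$ of $\iint S(\tilde\nu_{t,x})\,dx\,dt$. By \eqref{eq:Scont}, so is $I(\pi)$. The implicit constants depend only on $\pi$ and $T$. Therefore $A(\tau)\to I(\pi)$.

Now $A(\tau)$ is the average over $s\in[0,\tau)$ of the sums $\sum_i\FF_\tau(\pi_{s+i\tau,s+(i+1)\tau})$. Each sum is at most $\sup_\Pi I^\Pi(\pi)$, so $I(\pi)\le\sup_\Pi I^\Pi(\pi)$. By subadditivity and continuity, each sum is at least $\FF_T(\pi_{0,T})-o(1)$, so $I(\pi)\geq\FF_T(\pi_{0,T})$. Applying the last inequality on each interval of $\Pi$ gives $I(\pi)\geq I^\Pi(\pi)$.
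\end{proof}

\section{Large deviation bounds}\label{sec:ldp}

For $\pi\in\mathcal M(\mathcal D)$ let $\pi_{[k]}$ be the law of the linear interpolation of the path at the times of $\Pi_k$.

\begin{lemma}\label{lm:interp}
For every $\eps>0$,
\[
\lim_{k\to\infty}\limsup_{N\to\infty}N^{-2}\log\Pp\big(d_{\mathcal W}(\mu^N,\mu^N_{[k]})>2\eps\big)=-\infty .
\]
\end{lemma}

\begin{proof}
On this event there are at least $\eps N$ particles each of which makes at least $\eps N$ jumps during some interval of $\Pi_k$. There are at most $(2^k+1)^N$ ways to choose these particles and one interval for each. For a given choice use \eqref{eq:exp}, with $e^{2g_i}=2^k$ on the interval chosen for $i$ and $g_i=0$ otherwise. This bounds the probability by
\[
(2^k+1)^N\exp\big\{TN^2-\tfrac12\eps^2N^2k\log2\big\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
We first work along the subsequence \eqref{eq:sublimit}. The permutations at the times of $\Pi_k$ take at most $N!^{2^k}=e^{o(N^2)}$ joint values. The probability of each value is a product of $2^k$ transition probabilities. By \eqref{eq:sublimit}, $\mu^N_{[k]}$ therefore satisfies a large deviation principle at speed $N^2$ in the compact space of laws of paths that are linear on the intervals of $\Pi_k$. Its rate function is $I^{\Pi_k}$ if the marginals at the times of $\Pi_k$ are uniform, and $\infty$ otherwise.

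For the lower bound let $I(\pi)<\infty$ and $\eps>0$. Take $k$ so large that $d_{\mathcal W}(\pi,\pi_{[k]})<\eps$ and the $\limsup$ in Lemma \ref{lm:interp} is below $-I(\pi)-1$. Then
\begin{align*}
\Pp\big(d_{\mathcal W}(\mu^N,\pi)<4\eps\big)&\geq\Pp\big(d_{\mathcal W}(\mu^N_{[k]},\pi_{[k]})<\eps\big)-\Pp\big(d_{\mathcal W}(\mu^N,\mu^N_{[k]})>2\eps\big)\\
&\geq e^{-N^2(I(\pi)+o(1))},
\end{align*}
since $I^{\Pi_k}(\pi)\le I(\pi)$.

For the upper bound suppose that $\limsup N^{-2}\log\Pp(\mu^N\in\mathcal C)=-\ell>-\infty$. By Lemma \ref{lm:interp} and the large deviation principle for $\mu^N_{[k]}$, there are laws $\zeta_k$ of paths linear on $\Pi_k$ with $I^{\Pi_k}(\zeta_k)\le\ell$ and $d_{\mathcal W}(\zeta_k,\mathcal C)\to0$. By \eqref{eq:F1} the expectations of $\int\psi(\dot X_t)\,dt$ under $\zeta_k$ are bounded, so the $\zeta_k$ are tight in the space of continuous paths. A limit point $\pi$ is a permuton process and lies in $\mathcal C$. For $k\geq j$ we have $I^{\Pi_j}(\zeta_k)\le\ell$, so $I^{\Pi_j}(\pi)\le\ell$ for every $j$. By Proposition \ref{prop:rate}, $I(\pi)\le\ell$. The same tightness argument shows that the level sets of $I$ are compact.

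The map $\pi\mapsto\pi_{0,T}$ is continuous. By the case $k=0$ above, $\eta_{TN}$ satisfies a large deviation principle with rate function $\FF_T$. The contraction principle and uniqueness of rate functions give
\[
\FF_T(\mu)=\min\{I(\pi):\pi_{0,T}=\mu\}.
\]
Since $I$ does not depend on the subsequence, all these statements hold along the full sequence.
\end{proof}

\section{The exclusion process and Laguerre ensembles}\label{sec:laguerre}

Consider the interchange process on $\Z$. Let $\xi_t(x)=1$ if the label at site $x$ at time $t$ is at most $0$, and $\xi_t(x)=0$ otherwise. This is the symmetric exclusion process started from a step. Call a pair of sites $\{2j-1,2j\}$ \emph{mixed} if exactly one of them is occupied. The number of mixed pairs is even, and we denote it by $2D_t$.

For $\tau>0$ let $\mathcal B_\tau$ be the space of functions
\[
f(s)=\int_0^\tau J_0(2\sqrt{as})\,g(a)\,da,\qquad g\in L^2(0,\tau),
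\]
where $J_0$ is the Bessel function. The Hankel transform is unitary, so $\mathcal B_\tau$ is a closed subspace of $L^2(0,\infty)$ and $\|f\|_2=\|g\|_2$. Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of the quadratic form $\int_0^\infty|f(s)|^2e^{-s}\,ds$ on $\mathcal B_\tau$. They lie in $[0,1]$ and their sum is at most $\tau$. Let $Y_\tau$ be a sum of independent Bernoulli variables with means $\lambda_j$. In this section we prove the following comparison.

\begin{proposition}\label{prop:sandwich}
For all $t>0$ and $n\geq1$,
\[
\frac{\Pp(Y_{2t}\geq2n)}{2n+1}\le\Pp(D_t\geq n)^2\le\Pp(Y_{2t}\geq2n-1).
\]
\end{proposition}

\paragraph{A Pfaffian formula.}
We begin with a model in discrete time on the $4\ell$ sites $1-2\ell,\ldots,2\ell$. Initially the left half is occupied and the right half is empty. Let $s_y$ exchange the contents of the sites $y$ and $y+1$. On signed measures on configurations define
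\[
R_y(u)=\frac{1+us_y}{1+u}.
\]
These operators satisfy $R_y(u)R_y(-u)=1$ and the Yang--Baxter equation
\[
R_y(u)R_{y+1}(u+v)R_y(v)=R_{y+1}(v)R_y(u+v)R_{y+1}(u).
\]

Attach to the sites the parameters $(x_1,\ldots,x_{2\ell},-x_1,\ldots,-x_{2\ell})$. Whenever we exchange the parameters $\alpha,\beta$ at the sites $y,y+1$, we apply $R_y(\alpha-\beta)$. By the two identities, the measure obtained depends only on the final order of the parameters. Reordering them within either half at the start has no effect, because the initial configuration is constant there.

Take the final order $(x_1,-x_1,x_2,-x_2,\ldots,x_{2\ell},-x_{2\ell})$. It is reached in $2\ell-1$ rounds, in which $x_i$ is exchanged with $-x_j$, for $j<i$, in round $2\ell-i+j$. For positive $x_i$ each exchange is a swap performed with probability $\frac{x_i+x_j}{1+x_i+x_j}$. Let $2D$ be the number of mixed pairs at the end.

The next formula is a rational member of a family of Pfaffians for the six-vertex model on a triangle, and we prove it by the usual Izergin--Korepin argument (see \cite{Kup02}, \cite{BWZ15}, \cite{BFK23}, \cite{GGMW23}).

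\begin{lemma}\label{lm:pfaffian}
For distinct positive $x_i$ and any $\omega$,
\[
\E(1+\omega)^D=\Pf\Big[\frac{x_i-x_j}{x_i+x_j}+\omega\,\frac{x_i-x_j}{1+x_i+x_j}\Big]\Big/\Pf\Big[\frac{x_i-x_j}{x_i+x_j}\Big].
\]
\end{lemma}

\begin{proof}
Regard both sides as rational functions of $x_1,\dots,x_{2\ell}$. We first show that the left-hand side is symmetric. Number the four sites of the pairs $i$ and $i+1$ by $1,2,3,4$, and put $u=x_i-x_{i+1}$ and $v=x_i+x_{i+1}$. Start from the measure for which these sites carry $(x_i,x_{i+1},-x_{i+1},-x_i)$ and all other parameters are in their final places. Applying $R_2(v)R_3(u)$ gives our final measure. Applying $R_2(v)R_1(u)$ gives the final measure with $x_i$ and $x_{i+1}$ exchanged.

The dependence of $(1+\omega)^D$ on these four sites is through the factor $\chi_{12}\chi_{34}$, where $\chi_{ab}=\sqrt{1+\omega}$ if the sites $a,b$ have different contents and $\chi_{ab}=1$ otherwise. The adjoint of $R_2(v)$ turns this factor into a linear combination of $\chi_{12}\chi_{34}$ and $\chi_{13}\chi_{24}$. On each of these two functions $s_1$ and $s_3$ act in the same way. This proves the symmetry.

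After multiplication by $\prod_{i<j}(1+x_i+x_j)$, both sides are symmetric polynomials of degree at most $2\ell-1$ in each variable. For the right-hand side we use Schur's evaluation $\prod_{i<j}\frac{x_i-x_j}{x_i+x_j}$ of the denominator, the antisymmetry of the numerator, and its boundedness as $x_i\to\infty$.

When $x_1+x_{2\ell}=0$, both sides reduce to the same expressions in $x_2,\ldots,x_{2\ell-1}$. On the right this follows by taking residues in the two Pfaffians. On the left, the first exchange does nothing. Then $-x_1$ travels to its final place through occupied sites and $x_{2\ell}$ through empty sites. This leaves the two outer pairs unmixed and the smaller model between them.

By induction on $\ell$ and symmetry, the difference of the two polynomials is divisible by $\prod_{i<j}(x_i+x_j)$. By the degree bound it is a constant multiple of this product. Multiply all $x_i$ by a factor tending to infinity. Then every swap is performed and every pair is mixed, so both sides of the formula tend to $(1+\omega)^\ell$. Hence the constant is zero.
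\end{proof}

For $\beta=1,2,4$ and $\eps>0$, let $\mathrm L_\beta(n,\eps)$ be the \emph{Laguerre ensemble} of $n$ points in $(0,\infty)$ with density proportional to
\[
\prod_{i<j}|s_i-s_j|^\beta\prod_ie^{-\eps s_i}.
\]
The \emph{thinned count} of a point process is the number of points that remain when each point $s$ is kept independently with probability $e^{-s}$.

\begin{lemma}\label{lm:lse}
If all $x_i$ equal $\eps/2$, then $D$ is distributed as the thinned count of $\mathrm L_4(\ell,\eps)$. Moreover, the sequence $\Pp(D\geq n)$ is log-concave.
\end{lemma}

\begin{proof}
Let $f_i(s)=e^{-x_is}$. The entries of the numerator in Lemma \ref{lm:pfaffian} are
\[
\int_0^\infty(f_if_j'-f_i'f_j)(1+\omega e^{-s})\,ds.
\]
A change of basis in the span of the $f_i$ does not alter the ratio of the Pfaffians. Passing to divided differences and letting $x_i\to\eps/2$, we may take $f_i(s)=s^{i-1}e^{-\eps s/2}$. By de Bruijn's formula (\cite{dB55}) the numerator equals
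\[
\frac1{\ell!}\int\det\big[f_i(s_k),\ f_i'(s_k)\big]_{i\le2\ell,\,k\le\ell}\ \prod_{k=1}^\ell(1+\omega e^{-s_k})\,ds_k .
\]
The determinant is $\prod_{i<j}(s_i-s_j)^4\prod_ie^{-\eps s_i}$, which proves the first claim.

For the second claim, swap the two sites of each pair with probability $\frac12$ at the end. This does not change $D$. Let $g(z)=\E\prod_yz_y^{\xi(y)}$ be the generating polynomial of the resulting configuration $\xi$. Random swaps preserve the property of having no zeros when all variables lie in the upper half-plane (\cite[Theorem 4.20]{BBL09}). As $g$ is homogeneous, it also has no zeros when all variables lie in the right half-plane. Now
\[
g(z,z^{-1},z,z^{-1},\ldots)=\E\Big(\frac{z+z^{-1}}2\Big)^{2D},
\]
and for $\re z>0$ the square of $\frac12(z+z^{-1})$ takes every value outside $(-\infty,0]$. So the generating polynomial of $D$ has only real zeros. Hence $D$ is a sum of independent Bernoulli variables, and its tail is log-concave.
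\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sandwich}]
We use two identities of Forrester and Rains (\cite{FR01}). Let $O,O'$ be independent copies of $\mathrm L_1(2\ell,\eps/2)$. The first, third, fifth, \dots\ smallest points of $O$ form $\mathrm L_4(\ell,\eps)$, and those of $O\cup O'$ form $\mathrm L_2(2\ell,\eps)$.

Suppose $O$ and $O'$ have $a$ and $a'$ points in $[0,s]$. Then the two copies of $\mathrm L_4$ together have $\lceil a/2\rceil+\lceil a'/2\rceil$ points there, while $\mathrm L_2$ has $\lceil(a+a')/2\rceil$. The difference is $0$ or $1$. So if $Y$ is the thinned count of $\mathrm L_2(2\ell,\eps)$ and $D'$ is an independent copy of $D$, then $D+D'$ lies stochastically between $Y$ and $Y+1$. This gives
\[
\Pp(D\geq n)^2\le\Pp(D+D'\geq2n)\le\Pp(Y\geq2n-1)
\]
and, by log-concavity,
\[
\Pp(Y\geq2n)\le\sum_{i=0}^{2n}\Pp(D\geq i)\,\Pp(D\geq2n-i)\le(2n+1)\,\Pp(D\geq n)^2 .
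\]

Now put $\eps=t/\ell$ and let $\ell\to\infty$. (A similar limit of the Izergin determinant appears in \cite{Ste17}.) The rounds act alternately on even and odd edges, and swaps on the edges omitted from a round would have no effect. So the model converges to the exclusion process at time $t$, and $D\to D_t$ in distribution.

The ensemble $\mathrm L_2(2\ell,\eps)$ is determinantal with kernel
\[
\eps\sum_{i<2\ell}L_i(\eps s)L_i(\eps s')\,e^{-\eps(s+s')/2},
\]
where $L_i$ are the Laguerre polynomials. We have $|L_i(x)|\le e^{x/2}$, and $L_i(\eps s)\to J_0(2\sqrt{as})$ when $\eps i\to a$. So the kernel is bounded by $2t$ and converges to $\int_0^{2t}J_0(2\sqrt{as})J_0(2\sqrt{as'})\,da$, which is the kernel of the projection onto $\mathcal B_{2t}$. By dominated convergence in the Fredholm series, $\E(1+\omega)^Y\to\prod_j(1+\omega\lambda_j)$. Thus $Y\to Y_{2t}$ in distribution.
\end{proof}

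\section{Eigenvalue estimate}\label{sec:eigen}

\begin{proposition}\label{prop:eigen}
For all $\tau\geq2$ and $j\geq1$,
\[
\big|\log\lambda_j+\tau\Phi'(j/\tau)\big|\le C\log(j+\tau).
\]
\end{proposition}

We use the min-max principle, with test functions whose zeros follow an equilibrium measure on two intervals. The method is modelled on rational approximation theory (\cite{GR89}). Fix $j$ and $\tau$, and put $P=j+\tau$ and $\gamma=\tau\Phi'(j/\tau)$.

\paragraph{The potential.}
Let $k$ correspond to $u=j/\tau$ in \eqref{eq:Phi}, and set
\[
B=\frac{\pi^2\tau}{(K-E)^2},\qquad A=k^2B,\qquad b=\frac{AK}{K-E},\qquad\Sigma_1=[0,A],\qquad\Sigma_2=[B,\infty).
\]
By the expansions in the proof of Lemma \ref{lm:Phi}, the numbers $A,B,b,K$ lie between $P^{-C}$ and $P^C$.

\begin{lemma}\label{lm:potential}
There are a continuous function $U$ on $\mathbb C$ and a density $\rho\geq0$ supported on $\Sigma_1\cup\Sigma_2$ with the following properties.
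\begin{enumerate}
\item[(a)] $U=U(0)+U_1+U_2$, where $U_i(s)=\int_{\Sigma_i}\log|1-s/x|\,\rho(x)\,dx$. Moreover $\int_{\Sigma_1}\rho=j$.
\item[(b)] $U(s)=(s-\gamma)/2$ on $\Sigma_1$, $U=0$ on $\Sigma_2$, and $U(s)\le\min\{0,(s-\gamma)/2\}$ for all $s\geq0$.
\item[(c)] The function $U(s)-2\sqrt\tau\re\sqrt{-s}$ is bounded.
\item[(d)] $\rho(x)\le P^Cx^{-1/2}$ and $|U(s)-U(s')|\le P^C|s-s'|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta(x)=\sqrt{|x(x-A)(x-B)|}$. We need the standard integrals
\begin{gather*}
\int_0^A\frac{dx}\Delta=\int_B^\infty\frac{dx}\Delta=\frac{2K}{\sqrt B},\qquad
\int_0^A\frac{x\,dx}\Delta=AB\int_B^\infty\frac{dx}{x\Delta}=2\sqrt B\,(K-E),\\
\int_A^B\frac{dx}\Delta=\frac{2K'}{\sqrt B},\qquad
\int_A^B\frac{x\,dx}\Delta=AB\int_A^B\frac{dx}{x\Delta}=2\sqrt B\,E'.
\end{gather*}
Put $h(x)=\frac{\sqrt\tau}2\,\frac{b-x}{x\Delta(x)}$. Using $\sqrt{\tau/B}=(K-E)/\pi$, Legendre's relation and \eqref{eq:Phi1}, we obtain
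\begin{equation}\label{eq:periods}
\begin{gathered}
\int_B^\infty h=0,\qquad\int_A^Bh=\frac{KE'-(K-E)K'}\pi=\frac12,\\
\frac1\pi\int_0^Axh=\frac B{\pi^2}\big(k^2K^2-(K-E)^2\big)=j,\\
2\int_A^Bxh=\frac{2B}\pi\big(k^2KK'-(K-E)E'\big)=\gamma.
\end{gathered}
\end{equation}
The first identity forces $b>B$.

Define $\varphi$ in the upper half-plane by $\varphi(\infty)=0$ and
\[
\varphi'(s)=-\frac{\sqrt\tau}2\,\frac{b-s}{(-s)^{3/2}(A-s)^{1/2}(B-s)^{1/2}},
\]
with principal branches. The boundary values of $\varphi'$ on $(0,A)$, $(A,B)$ and $(B,\infty)$ are $ih$, $-h$ and $-ih$. By \eqref{eq:periods}, $\varphi(B)=0$ and $\varphi(A)=\frac12$. Hence $\re\varphi=\frac12$ on $\Sigma_1$, $\re\varphi=0$ on $\Sigma_2$, and $\im\varphi\le0$ on both. On the rest of the real line $\varphi$ is real, and $0\le\varphi\le\frac12$ on $[A,B]$.

Let $U(s)=\re\int_B^s\varphi$, extended by $U(\bar s)=U(s)$, and let $\rho=-\frac1\pi\im\varphi$ on the real line. Then $U$ is subharmonic with Riesz measure $\rho(x)\,dx$. Integration by parts and \eqref{eq:periods} give $\int_0^A\rho=j$ and $A-2U(A)=\gamma$, so (b) holds. At infinity $\varphi(s)=-\sqrt\tau(-s)^{-1/2}+O(|s|^{-3/2})$, which gives (c).

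Next we check that $|\varphi(x)|\le P^C|x|^{-1/2}$ for real $x$. On $(-\infty,A/2)$ and on $(2B,\infty)$ we have $|\varphi'(x)|\le P^C|x|^{-3/2}$. The integral of $|\varphi'|$ over $[A/2,A]\cup[B,2B]$ is at most $P^CK$, and over $[A,B]$ it is $\frac12$. This gives the bound. By the maximum principle for $\sqrt{-s}\,\varphi(s)$, it holds throughout the half-plane, and (d) follows.

Finally, $U-U_1-U_2$ is harmonic in $\mathbb C$ and is $O(|s|^{1/2})$ at infinity. So it is constant, which proves (a).
\end{proof}

\paragraph{Discretization.}
Let $n(x)=\int_0^x\rho$, and define $x_i$ by $n(x_i)=i-\frac12$. Then $x_1,\ldots,x_j$ lie in $\Sigma_1$ and the other points lie in $\Sigma_2$. Put
\[
Q_1(s)=\prod_{i\le j}\Big(1-\frac s{x_i}\Big),\qquad Q_2(s)=\prod_{i>j}\Big(1-\frac s{x_i}\Big).
\]

\begin{lemma}\label{lm:discrete}
There is an absolute constant $C_0$ such that for all $s\in\mathbb C$
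\[
|Q_1(s)|\le P^{C_0}e^{U_1(s)},\qquad|Q_2(s)|\le(P+|s|)^{C_0}e^{U_2(s)}.
\]
Moreover, $|Q_1|\geq P^{-C_0}e^{U_1}$ on $\Sigma_2$ and $|Q_2|\geq P^{-C_0}e^{U_2}$ on $\Sigma_1$.
\end{lemma}

\begin{proof}
Let $\delta$ be a sufficiently large fixed power of $1/P$. The counting function of the points $x_i$ differs from $n(x)$ by at most $\min\{1,P^C\sqrt x\}$. Integrating by parts, for $|\im s|\geq\delta$ we get
\[
\big|\log|Q_i(s)|-U_i(s)\big|\le\int_{\Sigma_i}\min\{1,P^C\sqrt x\}\,\frac{|s|}{x|x-s|}\,dx .
\]
This is at most $C\log P$ for $i=1$ and at most $C\log(P+|s|)$ for $i=2$.

On vertical lines, $|Q_i|$ and $U_i$ increase with $|\im s|$. By (d), $U_1+U_2$ increases by at most $1$ between the heights $0$ and $\delta$. So the upper bounds extend to all $s$. By (d) again, the points $x_i$ are at distance at least $P^{-C}$ from one another and from $A$ and $B$. Hence for $s\in\Sigma_2$
\[
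\log\frac{|Q_1(s+i\delta)|}{|Q_1(s)|}\le\sum_{l\le j}\frac{\delta^2}{(s-x_l)^2}\le1,
\]
and likewise for $Q_2$ and $s\in\Sigma_1$. This gives the lower bounds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eigen}]
\emph{Upper bound.} Let $f\in\mathcal B_\tau$ have norm $1$ and vanish at $x_1,\ldots,x_j$. Since $|J_0(z)|\le e^{|\im z|}$, the function $f$ is entire and
\[
|f(s)|\le\sqrt\tau\,\exp\big(2\sqrt\tau\re\sqrt{-s}\big).
\]
The function $\log|f/Q_1|-U_2-U(0)$ is subharmonic off $\Sigma_2$, and it is bounded above by (a) and (c). On $\Sigma_2$ it is at most $C\log P$, by (b) and Lemma \ref{lm:discrete}. By the maximum principle this bound holds everywhere. Thus $|f|\le P^Ce^U$, and (b) gives
\[
\int_0^\infty|f(s)|^2e^{-s}\,ds\le P^C\int_0^\infty\min\{e^{-s},e^{-\gamma}\}\,ds\le P^Ce^{-\gamma}.
\]
We have imposed $j$ linear conditions, so $\lambda_{j+1}\le P^Ce^{-\gamma}$.

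\emph{Lower bound.} Let $j_0=\lceil C_0\rceil+1$ and suppose $j\geq j_0$. Consider $f=RQ_2$, where $R$ is a nonzero polynomial of degree at most $j-j_0$. Put $M=\max_{\Sigma_1}|f(s)|e^{-s/2}$. The function $\log|R(s)(1+s)^{j_0}|-U_1(s)$ is subharmonic off $\Sigma_1$ and bounded above, so it is bounded by its maximum on $\Sigma_1$. By (b) and Lemma \ref{lm:discrete}, this maximum is at most $\log M+U(0)+\gamma/2+C\log P$. Therefore
\begin{equation}\label{eq:testfn}
|f(s)|\,|1+s|^{j_0}\le P^C(P+|s|)^{C_0}\,Me^{U(s)+\gamma/2},\qquad s\in\mathbb C.
\end{equation}
Since $U\le0$ on $[0,\infty)$, we get $\|f\|_2^2\le P^CM^2e^\gamma$. By (c), $f(z^2)$ is an entire function of exponential type at most $2\sqrt\tau$. By the Paley--Wiener theorem for the Hankel transform (\cite{Gri55}), every such function with $\|f\|_2<\infty$ belongs to $\mathcal B_\tau$.

By \eqref{eq:testfn}, (b) and (d), we have $|f(s)e^{-s/2}|\le P^CM$ within distance $P^{-C}$ of $\Sigma_1$. Cauchy's estimate shows that $|f(s)e^{-s/2}|\geq M/2$ on a subinterval of $\Sigma_1$ of length $P^{-C}$. Hence
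\[
\int_0^\infty|f(s)|^2e^{-s}\,ds\geq P^{-C}M^2\geq P^{-C}e^{-\gamma}\|f\|_2^2 .
\]
This holds on a space of dimension $j-j_0+1$, so $\lambda_{j-j_0+1}\geq P^{-C}e^{-\gamma}$.

By Lemma \ref{lm:Phi}, changing $j$ by a bounded amount changes $\gamma$ by $O(\log P)$. Together with $\lambda_1\le1$, the two bounds prove the proposition.
\end{proof}

\section{Asymptotics of relaxed sorting networks}\label{sec:asymptotics}

We first combine the last two sections.

\begin{lemma}\label{lm:tail}
For $N=2n$ and $1\le t\le N^2$ we have $\log\Pp(D_t\geq n)=-\EE(N,t)+O(N\log N)$.
\end{lemma}

\begin{proof}
Let $\tau=2t$ and $r\in\{N-1,N\}$. By independence and a union bound,
\[
\prod_{j\le r}\lambda_j\le\Pp(Y_\tau\geq r)\le\prod_{j\le r}\ \sum_{i\geq j}\lambda_i .
\]
The increments of $\tau\Phi'(j/\tau)$ in $j\geq1$ are at least $1/(C\tau)$. So Proposition \ref{prop:eigen} remains true with $\sum_{i\geq j}\lambda_i$ in place of $\lambda_j$. Hence
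\[
\log\Pp(Y_\tau\geq r)=-\sum_{j\le r}\tau\Phi'(j/\tau)+O(N\log N)=-\tau^2\Phi(N/\tau)+O(N\log N).
\]
As $\tau^2\Phi(N/\tau)=2\EE(N,t)$, the claim follows from Proposition \ref{prop:sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
We start with three reductions. By (M1) and \eqref{eq:size} we may assume that $N$ is large. We may assume that $N=2n$ is even, by (M2) and the bound $\EE(N+1,t)-\EE(N,t)\le CN\log N$ for $t\geq1$. Finally, it is enough to treat $t\le t_1=c_1N^2/\log N$, for a small absolute constant $c_1$ chosen below. Indeed, for $t\geq t_1$ both terms in the theorem are then $O(N\log N)$, by (M1) and \eqref{eq:size}. Write $\EE=\EE(N,t)$. For $t\le t_1$, \eqref{eq:size} gives
\begin{equation}\label{eq:large}
\EE\geq\frac{N\log N}{Cc_1}.
\end{equation}

We work with the process on $\Z$. Consider the events
\[
\mathcal A=\{h_t(a,N-a)\geq a\ \text{ for }1\le a<N\},\qquad
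\mathcal A'=\{h_t(0,N-2a)\geq a\ \text{ for }1\le a<N\}.
\]
By Proposition \ref{prop:shift} they have the same probability, which we call $R$.

Let $w$ reverse $\{1,\ldots,N\}$ and fix all other sites. Then $h_w(a,b)=\min\{a,N-b\}$ for $0\le a,b\le N$, and elsewhere $h_w$ takes the least possible value $(a-b)_+$. Since height functions increase in $a$ and decrease in $b$, the event $\mathcal A$ says exactly that the permutation at time $t$ lies above $w$. Censoring all edges outside $\{1,\ldots,N\}$ gives $p_t(\rev_N)\le R$.

The event $\mathcal A'$ says that for $1\le a<N$ the $a$-th particle of $\xi_t$ from the right is at a site $\geq N+1-2a$. The least such configuration $\xi^*$ has particles at $N-1,N-3,\ldots,1-N$ and at all sites $\le-N$. It has $N$ mixed pairs. Conversely, for even $b$ there are $h_t(0,b)$ particles to the right of $b$ and $h_t(0,b)+b$ holes at sites $\le b$. Every mixed pair contains one of these, so $2D_t\le2h_t(0,b)+b$. Thus $D_t\geq n$ implies $\mathcal A'$. Altogether
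\begin{equation}\label{eq:Rlower}
\max\{p_t(\rev_N),\Pp(D_t\geq n)\}\le R .
\end{equation}

For the converse we restrict the number of configurations. Let $r=C_2N$, with a large integer constant $C_2$. Let $\mathcal G$ be the event that $h_t(0,0)<2r$, no label $\le N$ is to the right of $N^4$, and no label $\geq1$ is to the left of $-N^4$.

A violation of one of the last two conditions requires $N^4-N$ given edges to ring in a given order. As $t\le N^2$, this has probability at most $e^{-N^3}\le e^{-2\EE}$. If $h_t(0,0)\geq2r$, then $r$ sites to the right of $r$ are occupied. The Chernoff bound for a random walk gives $\Pp(\xi_t(y)=1)\le(1+y/t)^{-y/4}$ for $y\geq1$. The probability that a given set of sites is occupied is at most the product of the one-site probabilities (\cite[Proposition VIII.1.7]{Lig85}). Hence
\[
\Pp(h_t(0,0)\geq2r)\le\Big(\sum_{y>r}(1+y/t)^{-y/4}\Big)^r\le(Cr)^r(1+r/t)^{-r^2/4}.
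\]
By \eqref{eq:size} this is at most $e^{-2\EE}$ if we choose first $C_2$ large and then $c_1$ small. So $\Pp(\mathcal G^c)\le2e^{-2\EE}$.

Give one color to the labels $\le0$, one to the labels $>N$, and a separate color to each of $1,\ldots,N$. On $\mathcal G$ the configuration of colors is determined by the positions of $1,\ldots,N$ and by the fewer than $4r$ sites where $\xi_t\neq\xi_0$. So it takes at most $(3N^4)^{N+4r}\le N^{CN}$ values, and so does $\xi_t$.

By (M3), each color configuration that occurs on $\mathcal A$ is at most as likely as that of $w$. By (M2), the latter has probability at most $p_t(\rev_N)$. By (M3) for two colors, each value of $\xi_t$ that occurs on $\mathcal A'$ is at most as likely as $\xi^*$, whose probability is at most $\Pp(D_t\geq n)$. Therefore
\begin{equation}\label{eq:Rupper}
R\le N^{CN}\min\{p_t(\rev_N),\Pp(D_t\geq n)\}+2e^{-2\EE}.
\end{equation}
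By Lemma \ref{lm:tail}, \eqref{eq:Rlower} and \eqref{eq:large}, the last term is at most $R/2$ when $c_1$ is small. Then \eqref{eq:Rlower} and \eqref{eq:Rupper} show that $p_t(\rev_N)$ and $\Pp(D_t\geq n)$ agree up to a factor $N^{CN}$. Lemma \ref{lm:tail} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
Let $q_M=W(N,M)/(N-1)^M$, and let $Z$ be the number of swaps up to time $TN$. This is a Poisson variable with mean $TN(N-1)$. So for $M/N^2\to m$
\begin{equation}\label{eq:joint}
\Pp(\eta_{TN}=\rev_N,\ Z=M)=q_M\exp\Big\{-N^2\Big(T-m+m\log\frac mT+o(1)\Big)\Big\}.
\end{equation}
The left-hand side is at most $p_{TN}(\rev_N)$. By Theorem \ref{th:B}, this gives the upper bound on $q_M$.

Write $T=e^\theta$. By Theorem \ref{th:B},
\[
N^{-2}\log\sum_MW(N,M)\frac{(TN)^M}{M!}\ \longrightarrow\ \Lambda(\theta):=T-2T^2\Phi\Big(\frac1{2T}\Big).
\]
Thus $\Lambda$ is convex, and it is analytic by Lemma \ref{lm:Phi}. With $u=1/(2T)$ we have
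\[
\Lambda'(\theta)=T+2T^2\big(u\Phi'(u)-2\Phi(u)\big).
\]
This is $\frac12+O(T^2\log\frac1T)$ as $T\to0$ and $T+O(1/T)$ as $T\to\infty$. So $\Lambda'$ is an increasing bijection from $\R$ onto $(\frac12,\infty)$. The expression maximized in $\mathcal J(m)$ is $m\theta-\Lambda(\theta)+m-m\log m$. Hence its unique maximizer is given by $\Lambda'(\log T_m)=m$, and $\mathcal J$ is continuous. The two limits of $\mathcal J$ follow by substituting the expansions of Lemma \ref{lm:Phi}.

For the lower bound take $m'\in(\frac12,m)$ and $T=T_{m'}$. Conditionally on $\eta_{TN}=\rev_N$, we have $N^{-2}\log\E e^{sZ}\to\Lambda(\theta+s)-\Lambda(\theta)$. So $Z/N^2\to m'$ in probability. Hence there are integers $M'$ with $M'/N^2\to m'$ whose conditional probability is $e^{-o(N^2)}$. By \eqref{eq:joint},
\[
q_{M'}=\exp\{-N^2(\mathcal J(m')+o(1))\}.
\]
For large $N$ the difference $M-M'$ is positive and even. By the Cauchy--Schwarz inequality, a symmetric random walk on $\Ss_N$ is at its starting point after an even number of steps with probability at least $1/N!$. So $q_M\geq q_{M'}/N!$, and letting $m'\to m$ finishes the proof.
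\end{proof}

\begin{proof}[Proof of Theorem \ref{th:shape}]
Let $T=T_m$. The random network is the interchange process up to time $TN$, conditioned on the event in \eqref{eq:joint}. By Theorem \ref{th:count}, this event has probability $\exp\{-N^2(I_0+o(1))\}$, where $I_0=2T^2\Phi(\frac1{2T})$. By Theorems \ref{th:A} and \ref{th:B}, $I_0$ is the value of $I$ on $\mathcal K_m$.

Let $\mathcal C_\delta$ be the closed set of those $\pi$ with $d_{\mathcal W}(\pi,\mathcal K_m)\geq\eps$ for which $\pi_{0,T}$ is at Wasserstein distance at most $\delta$ from the reverse permuton. Since $I$ has compact level sets, $\inf_{\mathcal C_\delta}I>I_0$ for some $\delta>0$. The upper bound of Theorem \ref{th:A} for $\mathcal C_\delta$ now gives the claim.
\end{proof}

\end{document}
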